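\documentclass[a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title{\textbf{Nonexistence of aspherical exact Lagrangians in affine conic bundles via loop rotation}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Yin Li proved that the affine conic bundle $xy+p(z_1,\cdots,z_{n-1})=1$, with $p$ a Brieskorn-Pham polynomial and $n\geq2$, contains no closed, orientable, exact Lagrangian $K(\pi,1)$. We give a short proof without Floer theory, by applying a Borsuk-Ulam argument to a finite-dimensional manifold of loops. The proof works for every smooth affine hypersurface whose weighted degree is less than the sum of the weights, and orientability is not needed.
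\end{abstract}

\section{Introduction}

\subsection{Overview}

Gromov \cite{mg} showed that $\C^n$ has no closed exact Lagrangian submanifolds. Milnor fibers always have some, namely their vanishing spheres, and one asks which other topological types occur. For simple surface singularities there are none, by a theorem of Ritter \cite{ar}. In higher dimensions, the standard obstruction is a \textit{dilation}, a class in the symplectic cohomology $\mathit{SH}^1(M)$ which the Batalin-Vilkovisky (BV) operator sends to the unit.

\begin{theorem}[\cite{ss}, Corollary 6.3]\label{theorem:dilation}
A Liouville manifold with a dilation contains no closed exact Lagrangian $K(\pi,1)$.
\end{theorem}

\begin{example}\label{example:known}
Theorem \ref{theorem:dilation} applies to the Milnor fibers of $z_1^2+z_2^2+z_3^2+p(z_4,\cdots,z_{n+1})$. Its $S^1$-equivariant refinement, due to Li \cite{yl2} and Zhou \cite{zz}, applies to those of $z_1^k+\cdots+z_{n+1}^k$ for $k\leq n$, by \cite{zz}, Theorem A.
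\end{example}

Our subject is the case of two squares.

\begin{theorem}[Li \cite{yl}, Theorem 1.5]\label{theorem:Li}
Let $n\geq2$, and let $M$ be the Milnor fiber of
\begin{equation}\label{eq:double}
z_1^2+z_2^2+p(z_3,\cdots,z_{n+1}),
\end{equation}
where $p=z_3^{k_3}+\cdots+z_{n+1}^{k_{n+1}}$ and all $k_j\geq2$. No closed, orientable, exact Lagrangian submanifold of $M$ is a $K(\pi,1)$ space.
\end{theorem}

Li combines a quasi-dilation with a theorem on central units in group algebras to show that such a Lagrangian would make $\mathit{SH}^0(M)$ infinite-dimensional. He then bounds this group by proving homological mirror symmetry for $M$ and computing Hochschild cohomology. The literature suggests two shortcuts. One is to bound $\mathit{SH}^0(M)$ by the Morse-Bott spectral sequence of \cite{kvk}. The other is to start from the computations of \cite{el} for $A_m$ surfaces and lift dilations or semi-dilations through Lefschetz fibrations, as in \cite{ss,zz}. Both still require symplectic cohomology with its BV operator, Viterbo functoriality, and the comparison of $\mathit{SH}^\ast(T^\ast L)$ with loop space homology.

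\subsection{New results}

We give a direct proof of Theorem \ref{theorem:Li} which uses none of these. Hypersurfaces in $\C^{n+1}$ carry the restriction of $\lambda=\frac12\sum_j(x_jdy_j-y_jdx_j)$, where $z_j=x_j+iy_j$. Given integers $a_1,\cdots,a_{n+1},\ell\geq0$, we say that a polynomial has \textit{weighted degree at most $\ell$} if each of its monomials $\prod_jz_j^{m_j}$ satisfies $\sum_ja_jm_j\leq\ell$.

\begin{theorem}\label{theorem:main}
Let $w\in\C[z_1,\cdots,z_{n+1}]$ have $0$ as a regular value and weighted degree at most $\ell$, where
\begin{equation}\label{eq:weight}
\ell<a_1+\cdots+a_{n+1}.
\end{equation}
Then no closed exact Lagrangian submanifold of $M=w^{-1}(0)$ is a $K(\pi,1)$ space.
\end{theorem}

\begin{corollary}\label{corollary:conic}
Theorem \ref{theorem:Li} holds. It remains true for any polynomial $p$ with an isolated singularity at the origin, and for non-orientable Lagrangians.
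\end{corollary}

Here is the idea. Consider the contractible loops in an exact Lagrangian $L$ whose $j$th coordinate extends over the unit disc with a pole of order at most $a_j$ at the origin. By exactness they form a compact space. The circle acts on it by rotation, with fixed set $L$. In counting parameters, the poles of the coordinates add $\sum_ja_j$ complex dimensions to those of $L$, and the pole of the equation $w=0$ removes $\ell$. If $L$ is aspherical, its orientation class extends equivariantly over all contractible loops, and a Borsuk-Ulam argument shows that the net gain cannot be positive.

The only facts about holomorphic curves that we quote are boundary regularity and compactness in the absence of bubbles. We also use the determinant line bundle and Cartan's model of equivariant cohomology. The complex structure is the standard one throughout, and there are no perturbations and no gluing.

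\begin{remark}
The ingredients have well-known sources. Truncating loops by their pole order and comparing equivariant Euler classes is Givental's approach to the quantum cohomology of hypersurfaces \cite{ag}. Finite-dimensional reduction followed by a Borsuk-Ulam argument is the method of Furuta and Bauer in Seiberg-Witten theory \cite{mf,bf}. The use of the free loop space to obstruct Lagrangian embeddings goes back to Viterbo \cite{cv} and Fukaya \cite{kf}, and asphericity enters here through the same fact as in \cite{kf,ss}. What we add is the combination of these ideas for loops on an exact Lagrangian.
\end{remark}

Section \ref{section:loops} constructs the spaces of loops, and Section \ref{section:equivariant} proves the Borsuk-Ulam lemma. Theorem \ref{theorem:main} and Corollary \ref{corollary:conic} are deduced in Section \ref{section:argument}. Section \ref{section:general} records further consequences.

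\section{Loops with poles}\label{section:loops}

Put $N=n+1$. In this section $w$ has $0$ as a regular value and weighted degree at most $\ell$, and $L\subset M=w^{-1}(0)$ is a closed, connected, exact Lagrangian submanifold. Neither (\ref{eq:weight}) nor asphericity is assumed yet.

\subsection{The setup}

We first thicken $L$ to a half-dimensional submanifold of $\C^N$. Choose a vector field $\xi$ near $L$ with $dw(\xi)=1$. Flowing $L$ along $\xi$ gives a submanifold
\[
P\cong L\times(-\epsilon,\epsilon)\subset\C^N,
\]
on which $w$ is the second coordinate. In particular $w|_P$ is real, with zero set $L$. For $q\in L$, the complex span of $T_qP=T_qL\oplus\R\xi$ is $T_qM\oplus\C\xi=\C^N$. Taking $\epsilon$ small, we may therefore assume that $P$ is totally real.

All loops are maps from $S^1=\{|t|=1\}$ of Sobolev class $W^{2,2}$. Functions of this class form a Banach algebra, in which trigonometric polynomials are dense. Write $[f]_m$ for the coefficient of $t^{-m}$ in the Fourier series of $f$. We say that $f$ has \textit{pole order at most $r$} if $[f]_m=0$ for all $m>r$. In that case $t^rf$ extends to a $C^1$ function on the closed unit disc, holomorphic in the interior. Bounds on pole orders add under multiplication, so for a loop $\gamma$ in $\C^N$,
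\begin{equation}\label{eq:pole}
\textrm{each }z_j\circ\gamma\textrm{ has pole order at most }a_j\ \Longrightarrow\ w\circ\gamma\textrm{ has pole order at most }\ell.
\end{equation}
Define
\begin{align*}
\cB&:=\{\textrm{contractible loops }\gamma\textrm{ in }P\textrm{ with }[w\circ\gamma]_0=0\},\\
\cZ&:=\{\gamma\in\cB\mid\gamma(S^1)\subset L,\textrm{ and each }z_j\circ\gamma\textrm{ has pole order at most }a_j\}.
\end{align*}
The space $\cB$ is a connected Hilbert manifold. Indeed,
\begin{equation}\label{eq:product}
\cB\cong\mathcal{L}_0L\times C,
\end{equation}
where $\mathcal{L}_0L$ is the manifold of contractible loops in $L$, and $C$ is the convex set of functions $S^1\to(-\epsilon,\epsilon)$ with mean zero.

The circle acts on $\cB$, continuously and by diffeomorphisms, via $(\zeta\cdot\gamma)(t)=\gamma(\zeta^{-1}t)$. The fixed points are the constant loops $L\subset\cZ$. We have $[\zeta\cdot\gamma]_m=\zeta^m[\gamma]_m$, and we denote by $\C_m$ the representation on which $\zeta$ acts as $\zeta^m$.

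\subsection{Compactness}

Let $A=\{\frac12<|t|\leq1\}$. We quote two standard facts (\cite{ms}, Appendix B and Chapter 4). First, a holomorphic map $(A,S^1)\to(M,L)$ of class $C^1$ is smooth. Second, suppose that there is no non-constant holomorphic sphere in $M$, and no non-constant holomorphic disc with boundary on $L$. Then any sequence of holomorphic maps $(A,S^1)\to(M,L)$, with bounded areas and with images in a fixed compact set, has a subsequence converging in $C^\infty_{\mathit{loc}}(A)$. In our case such spheres and discs are excluded by exactness and Stokes' theorem.

\begin{lemma}\label{lemma:compact}
$\cZ$ is compact.
\end{lemma}
\begin{proof}
A loop $\gamma\in\cZ$ extends to a holomorphic map $v=(v_1,\cdots,v_N)$ on the punctured disc. The function $t^\ell w(v(t))$ is holomorphic on the whole disc and vanishes on $S^1$, so $v$ takes values in $M$. The maximum principle also gives
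\[
|t^{a_j}v_j(t)|\leq\max_L|z_j|.
\]
Thus $v(A)$ lies in a compact subset of $M$ independent of $\gamma$, and Cauchy's estimates bound $dv$ uniformly on $|t|=\frac12$. Since $\lambda|_L$ is exact, the area
\[
\int_Av^\ast d\lambda=-\int_{|t|=1/2}v^\ast\lambda
\]
is uniformly bounded as well. Every sequence in $\cZ$ therefore has a subsequence converging smoothly on $S^1$. The conditions defining $\cZ$ pass to the limit.
\end{proof}

\subsection{Finite-dimensional reduction}

The space $\cZ$ may be singular, but it lies in a manifold of loops with poles of higher order. For an integer $R\geq0$, let $H_R\subset W^{2,2}(S^1,\C^N)$ be the closed span of the subspaces $t^{-m}\C^N$ with $m>R$, and let $\Pi_R$ be the Fourier projection onto $H_R$. The derivative of $\Pi_R|_\cB$ at $\gamma$ is the real linear operator
\begin{equation}\label{eq:D}
\Pi_R:T_\gamma\cB\to H_R.
\end{equation}

\begin{lemma}\label{lemma:Fredholm}
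The operator (\ref{eq:D}) is Fredholm of index $n+2NR$. At a constant loop $q\in L$ it is surjective, and $\eta\mapsto([\eta]_0,[\eta]_1,\cdots,[\eta]_R)$ identifies its kernel with $T_qL\oplus(\C^N)^R$.
\end{lemma}
\begin{proof}
For the Fredholm property we may take $R=0$, and replace $T_\gamma\cB$ by the space of all sections of $\gamma^\ast TP$, in which it has codimension one. As $\gamma$ is contractible, this bundle has a frame. As $P$ is totally real, the frame is a loop $G$ in $\mathit{GL}_N(\C)$. The operator becomes $f\mapsto\Pi_0(Gf)$ on loops $f$ in $\R^N$.

The commutator of $\Pi_0$ with multiplication by a matrix-valued loop is compact, because it has finite rank when the loop is a trigonometric polynomial. Modulo compact operators, our operator is therefore the composition of $f\mapsto\Pi_0f$ with $\Pi_0G:H_0\to H_0$. The first map is onto $H_0$, with kernel the constants. The second has the inverse $\Pi_0G^{-1}$ modulo compact operators. Hence both are Fredholm.

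Since $\cB$ is connected, the index can be computed at $q\in L$. There $T_q\cB$ consists of the loops $\eta$ in $T_qP$ with $[\eta]_0\in T_qL$. A loop lies in $T_qP$ if and only if $[\eta]_{-m}=\sigma[\eta]_m$ for all $m$, where $\sigma$ is the antilinear involution of $\C^N$ fixing $T_qP$. So $\eta$ is freely specified by $[\eta]_0\in T_qL$ and $\Pi_0\eta\in H_0$. This gives the remaining assertions.
\end{proof}

\begin{proposition}\label{proposition:Y}
For all large $R$, the set
\[
Y:=\{\gamma\in\cB\mid\Pi_R\gamma=0\textrm{, and (\ref{eq:D}) is surjective}\}
\]
contains $\cZ$. It is a smooth manifold of dimension $n+2NR$, on which $S^1$ acts smoothly.
\end{proposition}
\begin{proof}
Fix $\gamma\in\cB$. The subspace $\Pi_0(T_\gamma\cB)\subset H_0$ is closed and of finite codimension, so it has a complement spanned by finitely many trigonometric polynomials. Hence (\ref{eq:D}) is surjective for large $R$. Surjectivity is open in $\gamma$ and persists when $R$ increases. By Lemma \ref{lemma:compact}, it holds on all of $\cZ$ once $R$ is large. If also $R\geq\max_ja_j$, then $\cZ\subset Y$.

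By the implicit function theorem, $Y$ is a manifold of the stated dimension, and it is invariant under rotation. Near any of its points, finitely many Fourier coefficients define an immersion of $Y$. The circle acts continuously on $Y$ and linearly on these coefficients, so it acts smoothly on $Y$.
\end{proof}

\section{Equivariant cohomology}\label{section:equivariant}

We use real coefficients. Let $Y$ be a manifold with a smooth action of $S^1\cong\R/\mathbb{Z}$, generated by the vector field $X$. By Cartan's theorem \cite{gs}, the Borel cohomology $H^\ast_{S^1}(Y)$ is computed by the differential graded algebra
\[
\left(\Omega^\ast(Y)^{S^1}[u],\ d_{S^1}=d-u\iota_X\right),\qquad\deg u=2.
\]
Setting $u=0$ gives the map to ordinary cohomology. If $Y$ is oriented, integration of top-degree forms sends compactly supported elements to $\R[u]$. It lowers the total degree by $\dim Y$, and by Stokes' theorem it kills $d_{S^1}\beta$ whenever $\beta$ has compact support.

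The next lemma is a form of the Borsuk-Ulam theorem for circle actions, with the usual proof by Euler classes.

\begin{lemma}\label{lemma:BU}
Let $V$ and $W$ be finite sums of representations $\C_m$ with $m\geq1$. Let $Y$ be an oriented $S^1$-manifold of dimension $n+\dim_\R V$, and let $c:Y\to V$ and $s:Y\to W$ be smooth equivariant maps with compact zero sets. Suppose that $0$ is a regular value of $c$, and that some class $[\alpha]\in H^n_{S^1}(Y)$ has non-zero integral over $c^{-1}(0)$. Then $\dim V\leq\dim W$.
\end{lemma}
\begin{proof}
Choose a relatively compact, invariant open neighborhood of the two zero sets, and $\delta>0$ such that $|c|,|s|>\delta$ on its frontier. Replace $Y$ by this neighborhood. The sets $\{|c|\leq\delta\}$ and $\{|s|\leq\delta\}$ are now compact.

On $\C_m$, put $\theta=\frac{1}{2\pi}d\arg$, so that $\theta(X)=m$. Let $\rho$ be a radial function supported in the $\delta$-disc and equal to $1$ near the origin. The equivariantly closed form
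\[
\tau_m:=mu+d_{S^1}\left((1-\rho)\theta\right)=mu\rho-d\rho\wedge\theta
\]
is supported in $\operatorname{supp}\rho$ and has integral $1$. Taking products, with $\operatorname{supp}\rho$ small enough, gives equivariantly closed forms $\tau_V$ and $\tau_W$ of integral $1$, supported in the $\delta$-balls of $V$ and $W$. Without support conditions, they are cohomologous to the non-zero monomials $e(V),e(W)\in\R[u]$ obtained by multiplying the factors $mu$.

Both $c^\ast\tau_V$ and $s^\ast\tau_W$ have compact support. In the integral of $\alpha\wedge c^\ast\tau_V\wedge s^\ast\tau_W$ we may therefore replace either one by its monomial, and we obtain
\begin{equation}\label{eq:key}
e(W)\int_Y\alpha\wedge c^\ast\tau_V=e(V)\int_Y\alpha\wedge s^\ast\tau_W.
\end{equation}
The left integrand has total degree $\dim Y$, so only its $u=0$ part contributes. At $u=0$, the form $c^\ast\tau_V$ is Poincar\'{e} dual to $c^{-1}(0)$. Thus the left side equals $\pm e(W)\int_{c^{-1}(0)}\alpha\neq0$. The right integrand, which has total degree $n+\dim_\R W$, must then have degree at least $\dim Y=n+\dim_\R V$.
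\end{proof}

\section{The main argument}\label{section:argument}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Suppose that $L\subset M$ is a closed exact Lagrangian $K(\pi,1)$, and assume first that it is orientable. Take $R\geq\max_ja_j$ and $Y$ as in Proposition \ref{proposition:Y}, and put
\[
V:=\bigoplus_{j=1}^N\bigoplus_{0<m\leq R}\C_m,\qquad
W:=\Big(\bigoplus_{j=1}^N\bigoplus_{a_j<m\leq R}\C_m\Big)\oplus\bigoplus_{0<m\leq\ell}\C_m.
\]
Define smooth equivariant maps $c:Y\to V$ and $s:Y\to W$ by
\begin{align*}
c(\gamma)&:=\left([z_j\circ\gamma]_m\right)_{j,\ 0<m\leq R},\\
s(\gamma)&:=\left(\left([z_j\circ\gamma]_m\right)_{j,\ a_j<m\leq R},\ \left([w\circ\gamma]_m\right)_{0<m\leq\ell}\right).
\end{align*}
We check the hypotheses of Lemma \ref{lemma:BU}. Recall that loops in $Y$ have pole order at most $R$.

\medskip
\textit{(i) The zero set of $s$ is the compact set $\cZ$.} Clearly $s$ vanishes on $\cZ$. Conversely, if $s(\gamma)=0$, then each $z_j\circ\gamma$ has pole order at most $a_j$. So $[w\circ\gamma]_m$ vanishes for $m>\ell$ by (\ref{eq:pole}), for $0<m\leq\ell$ by the definition of $s$, and for $m=0$ by the definition of $\cB$. Since $w\circ\gamma$ is real, it is identically zero. Hence $\gamma$ lies in $L$, and $\gamma\in\cZ$.

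\medskip
\textit{(ii) The zero set of $c$ is $L$, and it is regular.} If $c(\gamma)=0$, then $\gamma$ and $w\circ\gamma$ extend holomorphically over the disc. Thus $s(\gamma)=0$, and $\gamma$ lies in $L$ by (i). The holomorphic disc which it bounds has area $\int\gamma^\ast\lambda=0$, so $\gamma$ is constant. Conversely, $c$ vanishes at each $q\in L$, and by Lemma \ref{lemma:Fredholm} its derivative there is the projection $T_qY\cong T_qL\oplus V\to V$.

\medskip
\textit{(iii) The class $[\alpha]$ exists.} The fiber of the evaluation map $\mathcal{L}_0L\to L$ is the identity component of the based loop space, which is weakly contractible because $L$ is aspherical. By (\ref{eq:product}), the inclusion $L\hookrightarrow\cB$ is a weak homotopy equivalence. Being equivariant, it also induces a weak equivalence of Borel constructions, so
\[
H^\ast_{S^1}(\cB)\cong H^\ast_{S^1}(L)=H^\ast(L)[u].
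\]
Extend a generator of $H^n(L)$ to $\cB$ by this isomorphism, and let $[\alpha]$ be its restriction to $Y$.

\medskip
\textit{(iv) $Y$ is orientable.} The Fredholm operators (\ref{eq:D}) have a real determinant line bundle over $\cB$, with fibers $\Lambda^{\mathrm{top}}\ker\otimes(\Lambda^{\mathrm{top}}\operatorname{coker})^\ast$ (\cite{ms}, Appendix A). Its restriction to $Y$ is $\Lambda^{\mathrm{top}}TY$. Its restriction to $L$ is $\Lambda^{\mathrm{top}}(TL\oplus V)$, which is trivial. Since $L\hookrightarrow\cB$ is a weak homotopy equivalence, the bundle is trivial on $\cB$, and hence on $Y$.

\medskip
Lemma \ref{lemma:BU} now gives
\[
NR=\dim_\C V\leq\dim_\C W=NR-\sum_ja_j+\ell,
\]
contradicting (\ref{eq:weight}).

If $L$ is not orientable, let $\widehat{L}$ be its orientation cover, which is again closed and aspherical. Then $\mathcal{L}_0\widehat{L}\times C\to\cB$ is an equivariant double cover. Let $\widehat{Y}$ be the preimage of $Y$. By (i) and (ii), the pullback of $s$ to $\widehat{Y}$ has compact zero set, and the pullback of $c$ has regular zero set $\widehat{L}$. Steps (iii) and (iv) apply to $\widehat{L}\hookrightarrow\mathcal{L}_0\widehat{L}\times C$, and Lemma \ref{lemma:BU} for $\widehat{Y}$ gives the same contradiction.
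\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:conic}]
As a Liouville manifold, the Milnor fiber of a polynomial $f$ is the completion of the intersection of a regular level set $f^{-1}(b)$ with a ball. The negative Liouville flow carries any closed exact Lagrangian into this intersection and preserves exactness. It is therefore enough to apply Theorem \ref{theorem:main} to $w=f-b$.

Let $f$ be as in (\ref{eq:double}), and let $k$ be the ordinary degree of $p$. Take
\[
a_1=a_2=k,\qquad a_3=\cdots=a_{n+1}=2,\qquad\ell=2k.
\]
Then $w$ has weighted degree at most $\ell$, and $\sum_ja_j=\ell+2(n-1)>\ell$. The same weights apply if $z_1^2+z_2^2$ is written as $xy$.
\end{proof}

\begin{remark}
The ratio of the Euler classes in (\ref{eq:key}) is
\[
\frac{e(W)}{e(V)}=\frac{\ell!}{a_1!\cdots a_{n+1}!}\,u^{\ell-\sum_ja_j},
\]
a hypergeometric coefficient of the kind found by Givental \cite{ag}. The proof shows that an aspherical exact Lagrangian forces this ratio to be a polynomial in $u$. A related link between such coefficients and discs on monotone Lagrangian tori is Tonkonog's quantum periods theorem \cite{dt}.
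\end{remark}

\section{Generalizations}\label{section:general}

The two squares in (\ref{eq:double}) were used only to verify (\ref{eq:weight}), so other Milnor fibers can be treated in the same way.

\begin{corollary}\label{corollary:weighted}
Let $f$ be a weighted homogeneous polynomial of degree $1$, with positive rational weights $q_1,\cdots,q_{n+1}$ and an isolated singularity at the origin. If $\sum_jq_j>1$, its Milnor fiber contains no closed exact Lagrangian $K(\pi,1)$. In particular, this holds for $z_1^{k_1}+\cdots+z_{n+1}^{k_{n+1}}$ whenever $\sum_j1/k_j>1$.
\end{corollary}
\begin{proof}
Let $\ell$ be a common denominator of the $q_j$, put $a_j=\ell q_j$, and argue as for Corollary \ref{corollary:conic}.
\end{proof}

Corollaries \ref{corollary:conic} and \ref{corollary:weighted} recover the nonexistence statements of Example \ref{example:known}, and exclude exact tori from the Milnor fibers of all simple surface singularities. For $n=2$ the inequality in Corollary \ref{corollary:weighted} is optimal, since Keating \cite{ak} constructed exact tori for all non-simple singularities. In every dimension, (\ref{eq:weight}) has to be strict: the hypersurface $z_1\cdots z_{n+1}=1$ has weighted degree $\sum_ja_j$, and it contains the exact Lagrangian torus $|z_1|=\cdots=|z_{n+1}|=1$.

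Our argument does not compute any Floer-theoretic invariant. It therefore says nothing about the mirror equivalence proved in \cite{yl}, or about the existence of the dilations and cyclic dilations conjectured in Section 5 of that paper.

\begin{thebibliography}{99}
\small
\bibitem{bf}S. Bauer and M. Furuta, \textit{A stable cohomotopy refinement of Seiberg-Witten invariants: I}, Invent. Math. 155 (2004), 1-19.
\bibitem{el}T. Etg\"{u} and Y. Lekili, \textit{Koszul duality patterns in Floer theory}, Geom. Topol. 21 (2017), 3313-3389.
\bibitem{kf}K. Fukaya, \textit{Application of Floer homology of Lagrangian submanifolds to symplectic topology}, in \textit{Morse theoretic methods in nonlinear analysis and in symplectic topology}, Springer, 2006, 231-276.
\bibitem{mf}M. Furuta, \textit{Monopole equation and the $11/8$-conjecture}, Math. Res. Lett. 8 (2001), 279-291.
\bibitem{ag}A. Givental, \textit{Homological geometry I. Projective hypersurfaces}, Selecta Math. (N.S.) 1 (1995), 325-345.
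\bibitem{mg}M. Gromov, \textit{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985), 307-347.
\bibitem{gs}V. Guillemin and S. Sternberg, \textit{Supersymmetry and equivariant de Rham theory}, Springer, 1999.
\bibitem{ak}A. Keating, \textit{Lagrangian tori in four-dimensional Milnor fibres}, Geom. Funct. Anal. 25 (2015), 1822-1901.
\bibitem{kvk}M. Kwon and O. van Koert, \textit{Brieskorn manifolds in contact topology}, Bull. Lond. Math. Soc. 48 (2016), 173-241.
\bibitem{yl}Y. Li, \textit{Nonexistence of exact Lagrangian tori in affine conic bundles over $\C^n$}, arXiv:2104.10050.
\bibitem{yl2}Y. Li, \textit{Exact Calabi-Yau categories and odd-dimensional Lagrangian spheres}, arXiv:1907.09257.
\bibitem{ms}D. McDuff and D. Salamon, \textit{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc. Colloq. Publ. 52, 2012.
\bibitem{ar}A. F. Ritter, \textit{Deformations of symplectic cohomology and exact Lagrangians in ALE spaces}, Geom. Funct. Anal. 20 (2010), 779-816.
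\bibitem{ss}P. Seidel and J. Solomon, \textit{Symplectic cohomology and $q$-intersection numbers}, Geom. Funct. Anal. 22 (2012), 443-477.
\bibitem{dt}D. Tonkonog, \textit{String topology with gravitational descendants, and periods of Landau-Ginzburg potentials}, arXiv:1801.06921.
\bibitem{cv}C. Viterbo, \textit{Exact Lagrange submanifolds, periodic orbits and the cohomology of free loop spaces}, J. Differential Geom. 47 (1997), 420-468.
\bibitem{zz}Z. Zhou, \textit{Symplectic fillings of asymptotically dynamically convex manifolds II--$k$-dilations}, arXiv:1910.06132.
\end{thebibliography}

\end{document}
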